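\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\eps}{\epsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Cov}{\mathrm{Cov}}

\title{Columnar phase in the lattice gas of hard cubes in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study random packings of $2\times\dots\times2$ cubes on $\Z^d$ at fugacity $\lambda$, with no interaction besides exclusion.
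For $d=3$, simulations indicate columnar order at high density, but such order has been proved for this model only when $d=2$, by Hadas and Peled.
We prove it in every dimension $d\ge2$.
For large $\lambda$ there are exactly $d2^{d-1}$ extremal periodic Gibbs measures, twelve when $d=3$.
Each breaks translational symmetry in exactly $d-1$ directions and has exponentially decaying correlations.
We also compute the pressure to order $\lambda^{-1}$.
For $d\ge3$, entropy lifts the degeneracy of the close packings in two stages: at order $\lambda^{-1/2}$ it forces space to be tiled by infinite tubes, and at order $\lambda^{-1}$ it arranges the tubes in a lattice.
The proof needs no classification of cube tilings.
It combines a sequential encoding of packings, which gives the sharp first-order entropy, with a parity argument that turns approximate tilings by tubes into exact ones.
\end{abstract}

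\section{Introduction}

In a columnar liquid crystal, particles form parallel columns which are fluid along their length and are packed in a periodic array.
For real disk-shaped molecules, attraction helps to build the columns.
It is natural to ask whether shape alone can do so, as Onsager~\cite{onsager} argued that it does for nematic order.

The basic three-dimensional test case is the gas of $2\times2\times2$ hard cubes on $\Z^3$.
The simulations of Vigneshwar--Mandal--Damle--Dhar--Rajesh~\cite{vigneshwar} find disordered, layered and crystalline phases as the density grows.
Close to full packing, the crystal melts along one axis and gives way to twelve columnar states.
A formal expansion in the same paper supports this last observation.
We prove it here, together with its analogue in every dimension.

\subsection{Mathematical background}

For many hard-core lattice gases with finitely many close packings, Pirogov--Sinai theory gives crystalline order at high fugacity; see Jauslin--Lebowitz~\cite{jl}.
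Cubes fall outside this theory because a whole column of them can slide.
For hard squares, Fr\"ohlich--Israel--Lieb--Simon~\cite{fils} recorded the expectation that the Gibbs measure is unique at high fugacity.
Mazel--Stuhl--Suhov~\cite{mss} made a uniqueness conjecture for sliding models on $\Z^3$, among them hard cubes (see the account in~\cite[Section~1.3.4]{hp}).

Hadas--Peled~\cite{hp} showed that $2\times2$ squares instead have four columnar phases, and predicted columnar order in higher dimensions.
Their proof is planar: it rests on the fact that horizontal and vertical boundaries between squares of different parities cannot meet.
In three dimensions, Disertori--Giuliani--Jauslin~\cite{dgj} proved nematic order for strongly anisotropic hard plates.
The other closely related results concern the models of Heilmann--Lieb~\cite{hl}, which have an attractive interaction.
He established nematic order in their Model~V~\cite{he-nematic}, in part of its parameter range, and columnar order in their Model~III~\cite{he}.
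In Model~III, energy forces the particles into crystalline layers, and entropy aligns the layers.
The introduction of~\cite{he} raises the problem of deriving the phases seen in simulations of purely hard cubes and plates.

Cubes have no orientation, and there is no energy to organize them.
Their close packings are also very complicated in high dimensions, where some contain no two cubes sharing a face~\cite{ls}.
To our knowledge, for $d\ge3$ even the existence of more than one Gibbs measure was open.

\subsection{Model and main results}

For $y\in\Z^d$, the \textbf{cube} at $y$ is $Q_y:=y+\{0,1\}^d$.
A \textbf{packing} is a set $\sigma\subseteq\Z^d$ whose cubes $Q_y$, $y\in\sigma$, are pairwise disjoint.
A probability measure on packings is a \textbf{Gibbs measure} at fugacity $\lambda$ if, for each finite $\Lambda$ and given $\sigma\setminus\Lambda$, every admissible choice of $\sigma\cap\Lambda$ has probability proportional to $\lambda^{|\sigma\cap\Lambda|}$.
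It is \textbf{periodic} if it is invariant under a full-rank sublattice of $\Z^d$.

A \textbf{label} is a pair $\pi=(i,u)$, where $1\le i\le d$ and $u=(u_j)_{j\ne i}\in(\Z/2\Z)^{d-1}$.
There are $d2^{d-1}$ labels.
Write
\[
\cL_\pi:=\{y\in\Z^d\mid y_j\equiv u_j \bmod 2\text{ for all }j\ne i\}.
\]

\begin{theorem}[Columnar order]\label{thm:main}
Let $d\ge2$.
There exist $\lambda_0,C>0$, depending only on $d$, such that for all $\lambda\ge\lambda_0$ there is a Gibbs measure $\P_\pi$ for each label $\pi=(i,u)$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item $\P_\pi$ is extremal, and is invariant under translation by $e_i$ and by $2e_j$ for $j\ne i$.
\item For all $y\in\Z^d$,
\[
\P_\pi(y\in\sigma)=\begin{cases}\frac12-\frac14\lambda^{-1/2}+O(\lambda^{-3/4})&\text{if }y\in\cL_\pi,\\ O(\lambda^{-1}\log^C\lambda)&\text{otherwise.}\end{cases}
\]
\item If $f,f'$ take values in $[-1,1]$ and depend only on $\sigma\cap A$ and $\sigma\cap A'$, respectively, then
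\[
|\Cov_{\P_\pi}(f,f')|\le C|A|\exp\{-\lambda^{-C}\operatorname{dist}(A,A')\}.
\]
\item The symmetries of $\Z^d$ permute the measures $\P_\pi$ as they permute the sets $\cL_\pi$.
\item The periodic Gibbs measures are exactly the convex combinations of the $\P_\pi$.
\end{enumerate}
\end{theorem}

By (b), the $d2^{d-1}$ measures are distinct.
For $d=3$, the theorem confirms the high-density picture of~\cite{vigneshwar} and disproves uniqueness for hard cubes.

Let $\Pi(\lambda):=\lim_n n^{-d}\log\sum_\sigma\lambda^{|\sigma|}$ be the pressure, the sum being over packings of the torus $(\Z/n\Z)^d$.

\begin{theorem}[Pressure]\label{thm:pressure}
For $d\ge2$, as $\lambda\to\infty$,
\[
2^d\,\Pi(\lambda)=\log\lambda+\lambda^{-1/2}+(d-1)\lambda^{-1}+o(\lambda^{-1}).
\]
\end{theorem}

For $d=2$, Theorem~\ref{thm:main} is in substance the theorem of~\cite{hp}, which has better decay rates, and Theorem~\ref{thm:pressure} agrees with the formal series of Ramola--Dhar~\cite{rd}.
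The correlation length in (c) is not optimal.
We use reflection positivity, so the proof does not cover cubes of side three or more.

\subsection{Proof strategy}

Put $\eps=\lambda^{-1/2}$, and call an infinite straight column of cross-section $2\times\dots\times2$ a \textbf{tube}.
Inside a tube, a gap of thickness one between consecutive cubes has weight $\eps$.
Such gaps give every tiling of space by tubes a free energy gain of $2^{-d}\eps$ per unit volume.
When $d=2$ there are four such tilings.
When $d=3$ there are uncountably many, since each layer of thickness two can choose the direction and offset of its own tubes.

\paragraph{Long columns}
We first show that no other structure gains as much.
We reveal a packing in order of increasing $x_1+\dots+x_d$.
A vacancy is either forced by what has already been seen, and then carries almost no entropy, or it comes in a group of at least $2^{d-1}$ vacancies.
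The only groups of exactly this size are the gaps above.
A gap may have any of $d$ directions, so this count overestimates the gain by a factor of $d$.
We remove the factor by predicting the direction from the past and averaging over reflections.
The chessboard estimate then shows that most points lie in exactly one long column, even on a prescribed two-dimensional plane.

\paragraph{Exact tubes}
If a box is partitioned into axis-parallel lines, then the indicator of the lines in direction $j$ does not depend on $x_j$, and these indicators sum to one.
An alternating sum over the corners of a random box therefore determines what happens on the axes through a point from what happens on flats of dimension at least two.
This gives \emph{every} point a tube.
The idea is modeled on self-correction in property testing~\cite{blr}.

\paragraph{Alignment}
The cheapest way to place a cube outside the tubes is to replace $k+1$ cubes, lying face to face in neighboring tubes, by $k$ shifted ones.
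These are the rods of the formal expansion in~\cite{rd}.
They have weight $\eps^2$, and there are most of them when the tubes form a lattice.
As in~\cite{he}, we compare partition functions by counting cheapest defects, but here the comparison must hold over all tube tilings.

\paragraph{Classification}
Finally, following the scheme of~\cite{hp}, we pass from the torus to periodic Gibbs measures and apply disagreement percolation~\cite{vdb}.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} collects the tools and proves the lower bound on the pressure.
Sections~\ref{sec:first}--\ref{sec:phases} carry out the four steps above, in order.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic definitions}

The constants $C,c>0$ depend only on $d$ and may change from line to line.
The fugacity is always large in terms of $d$, and $o(1)$ refers to $\lambda\to\infty$.
Set
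\[
\eps:=\lambda^{-1/2},\qquad z:=\lambda^{-1/2^d},\qquad g:=\lceil\log\lambda\rceil,
\]
so that $z^{2^{d-1}}=\eps$.
We often use that $g^Cz^c=o(1)$.

A point of $\Z^d$ is called a \textbf{site} when it indexes a cube and a \textbf{cell} when it is a point to be covered.
Distances are in the sup norm, and $B(x,\rho)$ is the closed ball.
A \textbf{box} is a product of integer intervals, some of which may be single points.
An $i$-line, $i$-segment or $i$-edge is parallel to $e_i$.
An \textbf{$i$-tube} is a set $\bigcup_{t\in\Z}Q_{y+te_i}$, and its \textbf{parity} is $(y_j\bmod2)_{j\ne i}$.

Given a packing $\sigma$, let $V$ be its set of \textbf{vacancies}, that is, uncovered cells.
If $x\in Q_y$ with $y\in\sigma$, put $\phi(x):=y\bmod2\in(\Z/2\Z)^d$.
Cubes cut a line in pieces of length two, so
\begin{equation}\label{eq:line}
\phi_i\text{ is constant on every $i$-segment without vacancies.}
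\end{equation}
For the same $x$ and $y$, let $\ell_i(x)$ be the supremum of those $s\ge0$ for which $y+2te_i\in\sigma$ for all $|t|\le s$.
Put $\ell_i:=0$ on $V$.
Then $\ell_i$ changes by at most one with each step along an $i$-line.
For $s\ge1$, we have $\ell_i(x)\ge s$ if and only if $\phi$ is defined and constant on $x+[-2s,2s]e_i$.

The side $n$ of the torus $\T_n:=(\Z/n\Z)^d$ is always a factorial which is large in terms of $\lambda$.
In particular, $n/2$ is divisible by all the lengths introduced below.
Packings of $\T_n$ are identified with periodic packings of $\Z^d$.
Define
\[
Z_n:=\sum_\sigma z^{|V|}=\lambda^{-n^d/2^d}\sum_\sigma\lambda^{|\sigma|}\ge1,\qquad \P_n(\sigma):=z^{|V|}/Z_n,
\]
and write $\E_n$ for the expectation under $\P_n$.

\subsection{Two geometric lemmas}

The first lemma is the non-crossing property that underlies~\cite{hp}.

\begin{lemma}\label{lem:planar}
On a two-dimensional rectangle parallel to $e_i$ and $e_j$ that contains no vacancy, at least one of $\phi_i,\phi_j$ is constant.
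\end{lemma}

\begin{proof}
By~\eqref{eq:line}, $\phi_i$ depends only on $x_j$ and $\phi_j$ only on $x_i$.
If neither is constant, then $(\phi_i,\phi_j)$ takes all four values on some square $\{a,a+1\}\times\{b,b+1\}$.
But the cube covering the cell with value $(a,b)\bmod2$ contains the whole square, a contradiction.
\end{proof}

\begin{lemma}\label{lem:cut}
Let a cube $Q$ be partitioned into at least two boxes.
Call an edge of $Q$ \textbf{cut} if its two cells lie in different parts.
Then at least $2^{d-1}$ edges are cut.
If equality holds, the cut edges are exactly the $j$-edges for some $j$, and we say that $Q$ is \textbf{split} in direction $j$.
Moreover, the lines through distinct edges of $Q$ are disjoint outside $Q$.
\end{lemma}

\begin{proof}
A cell in a part of codimension $m\ge1$ lies on exactly $m$ cut edges.
This gives the bound, with equality only if the parts are two opposite facets.
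A common point of two distinct such lines has every coordinate in the range of $Q$.
\end{proof}

\subsection{The chessboard estimate and thin sets}

Sites interact only at distance one.
Hence $\P_n$ is reflection positive with respect to hyperplanes of sites, which are the hyperplanes passing between cells.
The chessboard estimate~\cite[Theorem~5.8]{biskup} therefore takes the following form.
Tile $\T_n$ by translates $B_a$ of a box $B$ whose side lengths divide $n/2$.
Let $\vartheta_a$ be the composition of reflections in the faces of this tiling that maps $B$ to $B_a$.
If each $f_a\ge0$ depends only on the cubes meeting $B$, then
\begin{equation}\label{eq:chess}
\E_n\prod_a\vartheta_af_a\le\prod_a\Big(\E_n\prod_{a'}\vartheta_{a'}f_a\Big)^{|B|/n^d}.
\end{equation}
Taking $B$ to be one cell gives
\begin{equation}\label{eq:vac}
\P_n(A\subseteq V)\le z^{|A|}\qquad\text{for all }A\subseteq\T_n.
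\end{equation}

A random set of cells $X=X(\sigma)$ is \textbf{$(t,\alpha)$-thin} if, for all large $n$,
\[
\E_ne^{t|X\cap S|}\le e^{t\alpha|S|}\qquad\text{for all }S\subseteq\T_n.
\]
In that case,
\begin{equation}\label{eq:tail}
\P_n(|X\cap S|\ge\alpha|S|+s)\le e^{-ts}.
\end{equation}
By Jensen's inequality, $t$ may be decreased.
By H\"older's inequality, a union of $m$ sets which are $(t,\alpha)$-thin is $(t/m,m\alpha)$-thin.

Let $B$ be a box centered at the origin, and let $\Lambda_B\subseteq\T_n$ be the set of centers in the grid tiling by translates of $B$.
We call $X$ \textbf{$B$-local} if $\sigma\mapsto X(\sigma)$ commutes with translations and coordinate reflections, and $\{0\in X\}$ depends only on the cubes meeting $B$.

\begin{lemma}\label{lem:local}
If $X$ is $B$-local and $\P_n(|X\cap\Lambda_B|\ge\alpha|\Lambda_B|)\le e^{-tn^d}$ for all large $n$, then $X$ is $(t,2\alpha)$-thin.
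\end{lemma}

\begin{proof}
We have $\E_ne^{t|B||X\cap\Lambda_B|}\le e^{t\alpha n^d}+1\le e^{2t\alpha n^d}$.
By~\eqref{eq:chess}, $\E_ne^{t|B||X\cap S'|}\le e^{2t\alpha|B||S'|}$ whenever $S'$ lies in one coset of $\Lambda_B$.
Split $S$ among the $|B|$ cosets and apply H\"older's inequality.
\end{proof}

We say that a $(t,\alpha)$-thin set $X$ is \textbf{typical} in a box $D$ if
\[
|X\cap S|\le\alpha|S|+g^2/t\qquad\text{for every box }S\subseteq D.
\]
Let $D_1,\dots,D_m$ be disjoint boxes of volume at most $\lambda^C$.
Each has at most $\lambda^{2C}$ sub-boxes.
Applying~\eqref{eq:tail} to a union of one sub-box from each gives
\begin{equation}\label{eq:typical}
\P_n(X\text{ is typical in none of }D_1,\dots,D_m)\le(\lambda^{2C}e^{-g^2})^m\le e^{-mg^2/2}.
\end{equation}

The next lemma plays the role of the infinite-volume chessboard estimate of~\cite{hp}.

\begin{lemma}\label{lem:transfer}
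Let $\P$ be a periodic Gibbs measure.
\begin{enumerate}[label=(\alph*)]
\item If $f\ge0$ depends only on $\sigma\cap[2,n-1]^d$, then $\P(f)\le(1+\lambda)^{Cn^{d-1}}\E_nf$.
\item Let $\cE_v$ be the translate by $Lv$ of a local event, where $L\ge1$ is an integer.
Suppose that $\P_n(\bigcap_{v\in A}\cE_v)\le q^{|A|}$ for all large $n$ and all $A\subseteq\T_{n/L}$.
Then $\P(\bigcap_{v\in A}\cE_v)\le q^{|A|}$ for all finite $A\subseteq\Z^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\partial:=[1,n]^d\setminus[2,n-1]^d$.
Under either measure, $\partial$ is empty with conditional probability at least $(1+\lambda)^{-|\partial|}$ given all other sites.
Given that it is empty, the two laws of $\sigma\cap[2,n-1]^d$ coincide.

(b) Put $\cE:=\bigcap_{v\in A}\cE_v$.
Choose a multiple $L'>L\operatorname{diam}A$ of $L$ such that $\P$ is $L'\Z^d$-invariant.
Let $\cE^1,\dots,\cE^m$ be the $L'\Z^d$-translates of $\cE$ that depend only on $[2,n-1]^d$, so that $m\sim(n/L')^d$.
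For $s>0$, Jensen's inequality, (a), and expansion of the product give
\[
(1+s)^{m\P(\cE)}\le\P\Big(\prod_{a=1}^m(1+s\one_{\cE^a})\Big)\le(1+\lambda)^{Cn^{d-1}}(1+sq^{|A|})^m.
\]
Take $m$th roots, let $n\to\infty$, and then let $s\to0$.
\end{proof}

\subsection{Independent tubes and a lower bound}

Let $\kappa>1$ solve $\kappa^2=\eps\kappa+1$, so that $\log\kappa^2=\eps+O(\eps^3)$.
Let $\nu$ be the law of the stationary Markov chain $(\omega_y)_{y\in\Z}$ on $\{0,1\}$ that moves from $1$ to $0$ surely, and from $0$ to $1$ with probability $\kappa^{-2}$.
This is the hard-core gas in a single tube.
Its density is $p:=1/(1+\kappa^2)=\frac12-O(\eps)$, and its second eigenvalue is $-\kappa^{-2}$.
We identify $\omega$ with its support, and also write $\nu$ for a product of copies of $\nu$, one for each tube in a family.
Multiplying transition probabilities gives, for $\xi\subseteq[1,L-1]$ with no two consecutive points,
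\begin{equation}\label{eq:1d}
\lambda^{|\xi|}=(1-p)^{-1}(\lambda\kappa^2)^{L/2}\,\nu(\omega\cap[0,L]=\xi).
\end{equation}

\begin{lemma}\label{lem:1d}
If $0\le u_y\le\theta\le\eps/4$ for all $y$, and $u$ has finite support, then
\[
\nu\Big(\exp\sum_yu_y\omega_y\Big)\le\exp\Big\{\Big(\frac12+\frac{C\theta}{\eps}\Big)\sum_yu_y\Big\}.
\]
\end{lemma}

\begin{proof}
Put $v_y:=e^{u_y}-1\le(1+\theta)u_y\le2\theta$, and expand $\prod_y(1+v_y\omega_y)$.
For $y_1<\dots<y_m$,
\[
\nu(\omega_{y_1}\cdots\omega_{y_m})\le\tfrac12\prod_{a<m}\big(\tfrac12+\kappa^{-2(y_{a+1}-y_a)}\big).
\]
Expand this product too.
Each term divides the $y_a$ into consecutive groups, with a new group starting at each factor $\frac12$.
Since $\sum_{s\ge1}\kappa^{-2s}\le1/\eps$, the groups starting at $y$ have total weight at most $w_y:=\frac12v_y(1-2\theta/\eps)^{-1}$.
The expectation is thus at most $\prod_y(1+w_y)$.
\end{proof}

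For $k\ge1$, a \textbf{$k$-chain} in direction $j$ is a set of $k+1$ sites $\{y,y+2e_j,\dots,y+2ke_j\}$.
To \textbf{contract} it is to replace it by the \textbf{rod} $\{y+e_j,y+3e_j,\dots,y+(2k-1)e_j\}$.
The \textbf{region} of the rod is the union of the $k+1$ original cubes.
It consists of the $k$ new cubes and $2^{d-1}$ vacancies at each end.

\begin{proposition}\label{prop:lower}
$\log Z_n\ge2^{-d}\big(\eps+(d-1-o(1))\eps^2\big)n^d$.
\end{proposition}

\begin{proof}
Tile $[1,n]^d$ by the $d$-tubes of parity $(1,\dots,1)$, and let $\xi$ be a packing whose cubes lie in this box and in these tubes.
Let $F(\xi)$ count the $k$-chains in $\xi$ with $k\le g$ and direction other than $d$.
Let $I(\xi)$ be the sum of $\lambda^{-|\mathcal F|}$ over all families $\mathcal F$ of pairwise disjoint such chains.
Contracting the members of $\mathcal F$ gives a packing.
It determines $(\xi,\mathcal F)$: a cube outside the tubes reveals the direction of its rod through its parity, and the rod is the maximal face-to-face run through it in that direction.

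Each chain meets at most $\Delta:=Cg^3$ others.
Hence allowing the chains one at a time multiplies $I$ by at least $1+\lambda^{-1}(1+\lambda^{-1})^{-\Delta}$ each time, and $\log I\ge(1-o(1))F/\lambda$.
In each tube, $\omega_0=\omega_n=0$ has conditional probability at least $(\eps/\kappa)^2$ given $\omega\cap[1,n-1]$.
So~\eqref{eq:1d} and Jensen's inequality give
\[
\log Z_n\ge2^{-d}n^d\log\kappa^2+(1-o(1))\eps^2\nu(F)-Cgn^{d-1}.
\]
Finally, $n^{-d}\nu(F)\to(d-1)2^{1-d}\sum_{k=1}^gp^{k+1}=(d-1-o(1))2^{-d}$ as $n\to\infty$.
\end{proof}

\section{Most cubes belong to long columns}\label{sec:first}

\subsection{The first-order entropy bound}

Let $g\le r\le g^{64d}$ be an integer.
A cell $x$ is \textbf{$i$-active at scale $r$} if, for every $j\ne i$, the square $x+[-r,r]e_i+[-r,r]e_j$ contains no vacancy and $\phi_i$ is not constant on it.
By Lemma~\ref{lem:planar}, a cell is $i$-active for at most one $i$.
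Let $N_r$ be the set of cells that are active in no direction.

\begin{proposition}\label{prop:first}
$\displaystyle\sum_\sigma z^{|V|}\exp\{2^{-d}\eps|N_r|\}\le\exp\{(2^{-d}+Cr^{-1/4})\eps n^d\}$.
\end{proposition}

Fix a total order $\prec$ on $\Z^d$ that refines the order by height $h(x):=x_1+\dots+x_d$.
Thus $y$ is the first cell of $Q_y$.
Put $\rho:=2r$.
The \textbf{$i$-plate} at $x$ is the set $\{v\in Q_x\mid v_i=x_i\}$.
Call $\sigma$ \textbf{extendable} at $x$ if some packing $\sigma'$ covers $B(x,\rho)$ and agrees with $\sigma$ at all sites $y\prec x$ in $B(x,\rho+1)$.
In that case, each cell $v\prec x$ in $B(x,\rho)$ is covered by the same cube in $\sigma$ and in $\sigma'$.

\begin{lemma}\label{lem:surprise}
Suppose that $\sigma$ is extendable at a vacancy $x$.
Then $B(x,\rho)$ contains at least $2^{d-1}$ vacancies.
If it contains exactly this many, they form a plate at $x$.
\end{lemma}

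\begin{proof}
Let $\sigma'$ be an extension, with parity function $\phi'$.
No cube at a site preceding $x$ covers $x$, so $x\in\sigma'$.
If no cube of $\sigma$ meets $Q_x$, there are at least $2^d$ vacancies.
So let $Q$ be a cube of $\sigma$ meeting $Q_x$.
It is not a cube of $\sigma'$.

Consider any cube $Q'$ of $\sigma$, not belonging to $\sigma'$, whose cells lie in $B(x,3d+2)$ and have height at most $h(x)+3d$.
The cubes of $\sigma'$ partition $Q'$ as in Lemma~\ref{lem:cut}, and a $j$-edge is cut exactly when $\phi_j\ne\phi_j'$ on it.
Walk from a cut $j$-edge in direction $-e_j$.
Within $3d+1$ steps we reach a cell preceding $x$, where $\phi_j=\phi'_j$.
By~\eqref{eq:line}, we have passed a vacancy of $\sigma$.
Distinct cut edges give distinct vacancies, all in $B(x,\rho)$.
Taking $Q'=Q$ proves the lower bound.

Suppose that equality holds.
Then $Q$ is split in some direction $j$, and the vacancies lie behind $Q$, one on each of its $j$-lines.
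Let $Q'$ be a cube of $\sigma$ that meets one of these lines between $Q$ and the vacancy.
It has a cut $j$-edge by~\eqref{eq:line}, and the previous paragraph applies to it.
So $Q'$ is split in direction $j$ and each of its $j$-lines carries a vacancy.
Hence $Q'$ and $Q$ have the same $j$-lines.
It follows that all the vacancies have the same $j$th coordinate, so they form a plate.
Its first cell is $x$, because no cell of the ball preceding $x$ is vacant.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:first}]
Join two vacancies if their distance is at most $\rho$, and call the components \textbf{clusters}.
At most $(C\rho^d)^s$ possible clusters of size $s$ contain a given cell.
Put
\[
K:=r^{1/4},\qquad\tilde z:=ze^{\sqrt\eps},\qquad\tilde\eps:=\tilde z^{2^{d-1}}=\eps(1+O(\sqrt\eps)).
\]

\emph{Step 1: predicting the direction of a plate.}
The \textbf{$i$-rows} of a cell $x$ are the segments
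\[
\{x+u-de_i-te_j\mid0\le t<r\},\qquad j\ne i,\quad u\in\{0,1\}^d,\quad u_i=u_j=0.
\]
Their cells lie in $B(x,\rho)$ and precede $x$.
Suppose that all of them are covered.
Call a row \textbf{flat} if $\phi_i$ is constant on its cells with $t\ge1$.
Call it \textbf{stepped} if it is flat and $\phi_i$ takes the other value at $t=0$.
Define
\[
\gamma_i(x):=\begin{cases}1&\text{if no $i$-row of $x$ is flat},\\K^3&\text{if some $i$-row of $x$ is stepped},\\K^{-1}&\text{otherwise.}\end{cases}
\]
Let $\Theta(\sigma)$ be the product of $\gamma_i(x)$ over all $(i,x)$ for which the $i$-plate at $x$ is a cluster.

We claim that $\prod_\vartheta\Theta(\vartheta\sigma)\ge1$, where $\vartheta$ runs over the $2^d$ sign changes of the coordinates.
Follow one plate through the $2^d$ images.
If it never has a flat row, it contributes $1$.
Otherwise we may assume that its row $(j,u)$ is flat in $\sigma$.
The only vacancy in the rectangle $\{x+u+se_i-te_j\mid|s|\le d,\ 0\le t<r\}$ is $x+u$.
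By~\eqref{eq:line}, $\phi_i$ is constant on the part $t\ge1$, while on the line $t=0$ it takes opposite values for $s<0$ and $s>0$.
So the row is stepped either in $\sigma$ or in its reflection in coordinate $i$.
Reflections in coordinates other than $i,j$ merely permute the rows in direction $j$.
The plate therefore contributes $K^3$ in at least a quarter of the images, and at least $K^{-1}$ in the others.
This proves the claim.

Both $|V|$ and $|N_r|$ are invariant under reflections.
By the arithmetic-geometric mean inequality, it suffices to prove the proposition with an extra factor $\Theta(\sigma)$ in the sum.

\emph{Step 2: the exploration.}
Identify $\T_n$ with $[1,n]^d$, and let $D:=[\rho+2,n-\rho-1]^d$.
Reveal $\sigma\setminus D$.
Then visit the points $x\in D$ in the order $\prec$, determining whether $x\in\sigma$ and sometimes revealing an entire cluster.
Note that if no cube at an earlier site covers $x$, then $x\in\sigma$ exactly when $x\notin V$.
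At each $x$ we use the first of the following rules that applies.
\begin{enumerate}[label=(\roman*)]
\item If a cube at an earlier site covers $x$, or $x$ is within distance $\rho$ of a revealed cluster, then the status of $x$ is already determined.
\item If $\sigma$ is not extendable at $x$, then $B(x,\rho)$ contains a vacancy.
Reveal the cluster of the first one.
This cluster is new, and it determines the status of $x$.
\item Otherwise, call $x$ \textbf{open}.
Reveal whether $x\in\sigma$.
If not, reveal the cluster of $x$, which is new.
\end{enumerate}
The information revealed earlier determines which rule applies and, at an open point, the values $\gamma_i(x)$.

We assign weights to the possible outcomes.
In (ii), a cluster of size $s$ has weight $K^3\tilde z^s$.
These weights sum to at most $C\rho^dK^3\sum_{s\ge1}(C\rho^d\tilde z)^s\le1$.
In (iii), the outcome $x\in\sigma$ has weight $1$, the $i$-plate at $x$ has weight $\tilde\eps\gamma_i(x)$, and a cluster of size $s>2^{d-1}$ has weight $\tilde z^s$.
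By Lemma~\ref{lem:surprise} there are no other outcomes.
The weights of the last kind sum to at most $g^Cz\eps\le\eps/K$.
So the total in (iii) is at most
\[
\Gamma(x):=\exp\Big\{\tilde\eps\sum_i\gamma_i(x)+\eps/K\Big\}.
\]

After dividing the weights in (iii) by $\Gamma(x)$, the weights at every node of the decision tree sum to at most one.
Hence so do their products along the branches, for each value of $\sigma\setminus D$.
Distinct packings give distinct branches.
The product of the undivided weights along the branch of $\sigma$ is at least $\tilde z^{|V|}\Theta(\sigma)$, because a cluster that is never revealed contributes at most $K^3\tilde z\le1$ to the latter.
Therefore
\begin{equation}\label{eq:kraft}
\sum_\sigma\tilde z^{|V|}\Theta(\sigma)\prod_{x\text{ open}}\Gamma(x)^{-1}\le2^{n^d-|D|}.
\end{equation}

\emph{Step 3: summing the predictions.}
Fix $\sigma$ and consider the terms $\gamma_i(x)$ with $x$ open.
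Those equal to $K^{-1}$ sum to at most $dn^d/K$.
For fixed $(i,j,u)$, the points of a $j$-line whose row is stepped are at least $r-1$ apart.
So the terms equal to $K^3$ sum to at most $CK^3n^d/r=Cn^d/K$.

Suppose that $\gamma_i(x)=1$ and that $B(x,\rho)$ contains no vacancy.
Then $x\in\sigma$.
Every cell of $Q_x$ is $i$-active, since each square in the definition of activity contains an $i$-row of $x$.
In particular $i$ is unique, and there are at most $2^{-d}(n^d-|N_r|)$ such terms.
Altogether,
\[
\sum_{x\text{ open}}\sum_i\gamma_i(x)\le2^{-d}(n^d-|N_r|)+C\rho^d|V|+Cn^d/K.
\]
Since $C\rho^d\tilde\eps\le\sqrt\eps$, it follows that
\[
\prod_{x\text{ open}}\Gamma(x)\le(\tilde z/z)^{|V|}\exp\{2^{-d}\eps(n^d-|N_r|)+C\eps n^d/K\}.
\]
Insert this into~\eqref{eq:kraft} and use $n^d-|D|\le C\rho n^{d-1}$.
\end{proof}

\begin{corollary}\label{cor:first}
The following hold.
\begin{enumerate}[label=(\alph*)]
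\item $\P_n(|N_r|\ge Cr^{-1/4}n^d)\le\exp\{-\eps r^{-1/4}n^d\}$.
\item If $0\le u_x\le1$ for all $x\in\T_n$, then $\E_n\exp\sum_{x\in V}u_x\le\exp\{C\eps\sum_xu_x\}$.
\item $\P_n(S\cap V=\varnothing)\le e^{-c\eps|S|}$ for all $S\subseteq\T_n$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:lower}, $Z_n\ge\exp\{2^{-d}\eps n^d\}$, so (a) follows from Markov's inequality.
Proposition~\ref{prop:first} at fugacity $e^{-2^d}\lambda$ gives $\E_ne^{|V|}\le e^{C\eps n^d}$.
By Jensen's inequality, $\E_ne^{u|V|}\le e^{Cu\eps n^d}$ for $0\le u\le1$, and (b) follows from~\eqref{eq:chess}.
By~\eqref{eq:line}, at most $2^{dn^{d-1}}$ packings have no vacancy.
So $\P_n(V=\varnothing)\le e^{-c\eps n^d}$, and (c) follows from~\eqref{eq:chess}.
\end{proof}

\subsection{Regular cells}

We need control on arbitrary sets of cells, such as planes.
Applying Lemma~\ref{lem:local} to $N_r$ would multiply its density by a factor of order $r^d$, which is too much.
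We avoid this loss by using two scales and events supported on a single line.
Set
\[
r_1:=g^8,\qquad r_2:=g^{64d},\qquad M:=\lfloor\eps^{-1}r_2^{-d}\rfloor.
\]
A cell $x$ is \textbf{regular}, with \textbf{direction} $i$, if the following three conditions hold:
$\ell_i(x)\ge8M$; $\ell_j(x)\le M$ for all $j\ne i$; and none of the $d$ segments $x+[-M,M]e_j$ contains a vacancy.
Let $U$ be the set of cells that are not regular.

\begin{proposition}\label{prop:regular}
There is an integer $C_1=C_1(d)$ such that $U$ is $(\eps g^{-C_1},C_1/g)$-thin.
\end{proposition}

\begin{proof}
The \emph{cross} of $x$ is the union over $i$ of the boxes $\{v\mid|v_i-x_i|\le100M,\ |v_j-x_j|\le r_2\text{ for }j\ne i\}$.
It has $m\le C/(\eps r_2)\le1/\eps$ cells.
Let $W$ be the set of cells whose cross contains a vacancy.
Given $S$, let $u_v$ be $\eps$ times the number of $x\in S$ whose cross contains $v$.
Then $u_v\le1$, $\sum_vu_v=\eps m|S|$, and $\eps|W\cap S|\le\sum_{v\in V}u_v$.
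By Corollary~\ref{cor:first}(b), $W$ is $(\eps,C/r_2)$-thin.
Together with Corollary~\ref{cor:first}(a), this gives
\begin{equation}\label{eq:WN}
\P_n(|W\cup N_r|\ge Cr^{-1/4}n^d)\le e^{-\eps n^d/r_2}\qquad\text{for }r\in\{r_1,r_2\}.
\end{equation}

For the same $r$, we claim that
\begin{equation}\label{eq:persist}
x\notin W\cup N_r\quad\Longrightarrow\quad\text{for some }i,\ \ \ell_i(x)\ge50M\text{ and }\ell_j(x)<r\text{ for all }j\ne i.
\end{equation}
Indeed, let $x$ be $i$-active and let $j\ne i$.
The rectangle $x+[-100M,100M]e_i+[-r,r]e_j$ has no vacancy and $\phi_i$ is not constant on it.
By Lemma~\ref{lem:planar}, $\phi_j$ is constant on it.
With~\eqref{eq:line}, this shows that $\phi$ is constant on $x+[-100M,100M]e_i$, and that $\phi_i$ is not constant on $x+[-r,r]e_j$.
This proves~\eqref{eq:persist}.

For $s\in\{2r_1,4r_1,8r_1,\dots\}$ with $s\le8M$, let $Y_{i,s}:=\{x\mid s\le\ell_i(x)<2s\}$.
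This set is $B$-local for the segment $B=[-4s,4s]e_i$.
If $x\in Y_{i,s}$, then $r_1\le\ell_i\le20M$ on $x+[-s/2,s/2]e_i$.
By~\eqref{eq:persist}, this segment lies in $W\cup N_{r_1}$.
Hence
\[
|Y_{i,s}\cap\Lambda_B|/|\Lambda_B|\le9\,|W\cup N_{r_1}|/n^d.
\]
By~\eqref{eq:WN} and Lemma~\ref{lem:local}, $Y_{i,s}$ is $(\eps/r_2,Cg^{-2})$-thin.
There are at most $dg$ pairs $(i,s)$, so the union $Y$ of these sets is $(\eps g^{-C},C/g)$-thin.
It contains every cell with $2r_1\le\ell_i\le8M$ for some $i$.

Let $X$ be the set of cells for which the number of directions $i$ with $\ell_i\ge2r_1$ is not exactly one.
It is $B$-local for $B=B(0,4r_1)$, and $X\subseteq Y\cup W\cup N_{r_2}$ by~\eqref{eq:persist}.
Thus
\[
|X\cap\Lambda_B|\le|Y\cap\Lambda_B|+|W\cup N_{r_2}|.
\]
We have $r_2^{-1/4}n^d\le|\Lambda_B|/g$.
So by~\eqref{eq:tail} and~\eqref{eq:WN}, the right-hand side exceeds $C|\Lambda_B|/g$ with probability at most $\exp\{-\eps g^{-C}n^d\}$.
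By Lemma~\ref{lem:local}, $X$ is $(\eps g^{-C},C/g)$-thin.
Finally, $U\subseteq X\cup Y\cup W$.
\end{proof}

\section{Tilings by tubes}\label{sec:tubes}

Put $R:=g^{C_1+64d^2+4}$, so that $g^{C_1+3}/\eps\le RM\le M^2$.
Call a box $H$ \textbf{clean} if $U$ is typical in the $\lambda$-neighborhood of $H$.
In this section, \emph{most} means all but a fraction $C/g$.
In the $\lambda$-neighborhood of a clean box,
\begin{equation}\label{eq:most}
\text{most cells of every box with at least $RM$ cells are regular.}
\end{equation}
The arguments of this section are deterministic consequences of~\eqref{eq:most}.
Throughout, $H$ is clean and $H'$ is its $\lambda/2$-neighborhood.

\subsection{Every cell has a tube}

\begin{proposition}\label{prop:tubes}
There is a family of disjoint tubes covering $H'$ with the following properties.
Let $x\in H'$ lie in the $i$-tube $T$ of the family.
\begin{enumerate}[label=(\alph*)]
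\item For most $t\in[1,M]$, the cell $x+te_i$ is covered by a cube contained in $T$, and $\ell_j(x+te_i)<4M$ for all $j\ne i$.
\item For most $t\in[-RM,RM]$, the cell $x+te_i$ is covered by a cube contained in $T$, $\ell_i(x+te_i)\ge4M$, and $\ell_j(x+te_j)<4M$ for all $j\ne i$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $x$ range over the $3\lambda/4$-neighborhood of $H$.
Since $RM=o(\lambda)$, \eqref{eq:most} applies to all boxes used below.
Define
\[
a_j(v):=\one\{\ell_j(v)\ge4M\},\qquad b_i(v):=\sum_{j\ne i}a_j(v).
\]
If $v$ is regular, then $\sum_ja_j(v)=1$.
If moreover $v'=v+te_j$ with $|t|\le M$, then
\begin{equation}\label{eq:edge}
a_j(v')=a_j(v),\qquad\phi_j(v')=\phi_j(v),\qquad\text{and }\phi(v')=\phi(v)\text{ if $v$ has direction $j$.}
\end{equation}

\emph{Step 1: the direction of the tube.}
Let $t_1,\dots,t_d$ be independent and uniform on $[1,M]$.
For $I\subseteq\{1,\dots,d\}$, put $x_I:=x+\sum_{i\in I}t_ie_i$.
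If $|I|\ge2$, then $x_I$ is uniform on a box with at least $M^2$ cells.
So with probability at least $1-C/g$, all these points are regular.
On this event,
\[
d-1=\sum_{|I|\ge2}(-1)^{|I|}=\sum_j\sum_{|I|\ge2}(-1)^{|I|}a_j(x_I)=\sum_j\sum_{i\ne j}a_j(x_{\{i,j\}})=\sum_ib_i(x+t_ie_i).
\]
In the third equality, the terms $I$ and $I\cup\{j\}$ with $j\notin I$ and $|I|\ge2$ cancel by~\eqref{eq:edge}.
The last equality also uses~\eqref{eq:edge}.

The summands on the right are independent.
Conditioning on all but one of them shows that $b_i(x+te_i)$ takes a single value $\beta_i(x)$ for most $t\in[1,M]$.
It follows that $\sum_i\beta_i(x)=d-1$.
The windows for $x$ and $x+e_i$ differ by one cell, so $\beta_i$ is constant along $i$-lines.
Hence $b_i=\beta_i(x)$ on most of the segment $x+[-RM,RM]e_i$.
Most cells of this segment are regular by~\eqref{eq:most}, and these have $a_i+b_i=1$.
Therefore
\begin{equation}\label{eq:long}
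\beta_i(x)\in\{0,1\},\qquad\text{and }a_i=1-\beta_i(x)\text{ on most of }x+[-RM,RM]e_i.
\end{equation}
In particular, exactly one $i$ has $\beta_i(x)=0$.
Fix this $i$.

\emph{Step 2: the parity of the tube.}
Let $t_i'$ be an independent copy of $t_i$, and put $y:=x+t_ie_i$ and $y':=x+t_i'e_i$.
Consider the points
\[
y+\sum_{j\in I}t_je_j\quad\text{and}\quad y'+\sum_{j\in I}t_je_j,\qquad I\subseteq\{1,\dots,d\}\setminus\{i\},
\]
as the $2^d$ vertices of a hypercube graph, counted as distinct even if $y=y'$.
With probability at least $1-C/g$, all vertices other than $y,y'$ are regular and $b_i(y)=b_i(y')=0$.

On this event, join each vertex other than $y,y'$ to its neighbor along its own direction $l$.
That neighbor has $a_l=1$ by~\eqref{eq:edge}.
It is not $y$ or $y'$, since that would require $l\ne i$ and contradict $b_i=0$.
So it is regular with direction $l$.
We obtain a perfect matching of the vertices other than $y,y'$, and $\phi$ agrees at the two ends of each matching edge.

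Fix $j\ne i$ and add to the matching all $j$-edges of the hypercube.
In the resulting multigraph, $y$ and $y'$ have degree one and all other vertices have degree two.
So a path joins $y$ to $y'$.
By~\eqref{eq:edge}, $\phi_j$ is constant along it.

Thus $(\phi_j)_{j\ne i}$ agrees at $y$ and $y'$ with probability at least $1-C/g$.
Consequently it takes a single value $\psi(x)$ at $x+te_i$ for most $t\in[1,M]$.
As before, $\psi$ is constant along the $i$-line through $x$.
Let $T(x)$ be the $i$-tube of parity $\psi(x)$ containing $x$.
Then (a) holds, and (b) follows from (a) along the line together with~\eqref{eq:long}.

\emph{Step 3: consistency.}
We know that $T(x+e_i)=T(x)$.
Let $x'\in T(x)$ with $x'_i=x_i$.
For most $t\in[1,M]$, the cells $x+te_i$ and $x'+te_i$ are covered by the same cube, so they have the same values of $b_i$ and $\phi$.
Hence $T(x')=T(x)$.
So the tubes $T(x)$, $x\in H'$, partition $H'$.
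Two intersecting tubes that both meet the box $H'$ intersect within it, so distinct tubes of the family are disjoint.
\end{proof}

\subsection{Cubes outside the tubes}

From now on, the tubes of a clean box are those of Proposition~\ref{prop:tubes}.
Call a cube of $\sigma$ in $H'$ \textbf{stray} if it lies in none of them.

\begin{lemma}\label{lem:short}
Every $j$-segment $S\subseteq H'$ of $R$ cells that does not lie in a $j$-tube meets a cube of $\sigma$ contained in a tube.
\end{lemma}

\begin{proof}
Suppose not.
For some $i\ne j$, at least $R/d$ cells of $S$ lie in $i$-tubes.
Let $x$ be one of them, and let $t$ be as in Proposition~\ref{prop:tubes}(a).
If $x+te_i$ were regular, its direction would be $i$, and then $x$ too would be covered by a cube in its tube.
So $x+te_i\in U$.
Thus at least a fraction $1/(2d)$ of the box $S+[1,M]e_i$ lies in $U$, contradicting~\eqref{eq:most}.
\end{proof}

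Let $\cV_m$ be the set of $x$ for which $B(x,3R)$ contains at least $m$ vacancies.
A chain in direction $j$ is \textbf{transverse} to a family of tubes if each of its cubes lies in a tube of the family with direction other than $j$.

\begin{lemma}\label{lem:rod}
Let $Q_y$ be stray, with $y\in H$.
Then $y\in\cV_{2^d}$.
If $y\notin\cV_{2^d+1}$, then $y$ belongs to a rod in $\sigma$, with vacant ends, which is the contraction of a transverse $k$-chain with $k\le R$.
Distinct rods arising in this way have disjoint regions.
\end{lemma}

\begin{proof}
The tubes partition $Q_y$ as in Lemma~\ref{lem:cut}.
The line through a cut $j$-edge lies in no $j$-tube, so the tubes divide it into consecutive pairs of cells.
The cube $Q_y$ is out of step with these pairs.
So is every cube along the line, in either direction, up to the first vacancy.
All these cubes are stray, and by Lemma~\ref{lem:short} they cover fewer than $R$ cells of the line.
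Each cut edge thus gives two vacancies within distance $R$ of $y$.
By Lemma~\ref{lem:cut}, there are at least $2^d$ in total.

Suppose that $B(y,3R)$ contains exactly $2^d$ vacancies.
Then $Q_y$ is split in some direction $j$, and each of its $j$-lines has one of these vacancies on each side of $Q_y$.
Apply the first paragraph to a cube met on such a line before the vacancy.
It too is split in direction $j$, and each of its $j$-lines contains vacancies of $B(y,3R)$.
So it has the same $j$-lines as $Q_y$.
These cubes therefore form a rod with vacant ends.
Each facet perpendicular to $e_j$ of a cube of the rod lies in a tube of width two in direction $j$, and that tube does not contain the opposite facet.
Hence the cubes of the corresponding chain lie in tubes, and the chain is transverse.

Two such rods sharing a cube coincide, since each is the maximal run through that cube in the direction in which it is split.
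If their regions share a vacancy, then all vacancies of the second region lie in $B(y,3R)$.
The two regions then have the same vacancies, and each is the smallest box containing them.
\end{proof}

\section{Alignment of the tubes}\label{sec:second}

To apply the chessboard estimate, we read off the tubes from single lines.
Put $\tau_i(x):=u$ if, for more than half of the $t\in[-RM,RM]$,
\[
\ell_i(x+te_i)\ge4M\quad\text{and}\quad(\phi_j(x+te_i))_{j\ne i}=u.
\]
Put $\tau_i(x):=*$ if there is no such $u$.
By Proposition~\ref{prop:tubes}(b), within distance $\lambda/2$ of a clean box,
\begin{equation}\label{eq:tau}
\tau_i(x)=\begin{cases}\text{the parity of the tube containing }x&\text{if that tube is an $i$-tube},\\ *&\text{otherwise.}\end{cases}
\end{equation}
Let $E_i$ be the set of $x$ with $\tau_i(x)\ne\tau_i(x\pm e_j)$ for some $j\ne i$ and some sign.

\begin{proposition}\label{prop:align}
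Each $E_i$ is $(\lambda^{-2d-2},1/2)$-thin.
\end{proposition}

\subsection{The partition function of a family of tubes}

Let $H$ be a box with all sides equal to $L_1:=\lceil\lambda^2\rceil$.
A \textbf{tube family} in $H$ is a set $\cT$ of disjoint tubes, each of which contains a cube inside $H$.
There are at most $2^{dL_1^{d-1}}$ tube families, and each satisfies $2^{d-1}L_1|\cT|\le|H|$.
An $i$-tube $T\in\cT$ is \textbf{exposed} if $T\pm2e_j\notin\cT$ for some $j\ne i$ and some sign.
Let $e(\cT)$ be the number of exposed tubes.

Call a site $y$ \textbf{allowed} if $Q_y$ lies in $H$ and in a tube of $\cT$.
For a packing $\xi$ of allowed sites, let $F(\xi)$ be the number of transverse $k$-chains in $\xi$ with $k\le R$.

\begin{lemma}\label{lem:family}
Uniformly in $\cT$,
\[
\sum_\xi\lambda^{|\xi|-|H|/2^d}e^{F(\xi)/\lambda}\le\exp\Big\{2^{-d}\big(\eps+(d-1+o(1))\eps^2\big)|H|-\tfrac1{16}\eps^2L_1e(\cT)\Big\}.
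\]
\end{lemma}

\begin{proof}
By~\eqref{eq:1d}, the left-hand side is at most $2^{|\cT|}\kappa^{2|H|/2^d}\nu(e^{F/\lambda})$.
Here $|\cT|=o(\eps^2)|H|$.

Let $\mathcal S$ be the set of transverse $k$-chains of allowed sites with $k\le R$.
Divide it into $P\le CR^2$ classes according to the direction $j$, the length $k$, and the residue modulo $2(k+1)$ of the $j$th coordinate of the first site.
The contribution of one class to $F$ has the form
\[
F'=\sum_y\omega_y\,\omega_{y+2e_j}\cdots\omega_{y+2ke_j}.
\]
All sites of a tube with direction other than $j$ have the same $j$th coordinate.
So the tubes that occur in the different positions $0,1,\dots,k$ of these products form disjoint sets, which are independent under $\nu$.
Integrate out these sets one after another, using Lemma~\ref{lem:1d} with $\theta=P/\lambda$.
Each integration multiplies the coefficient in the exponent by at most $\frac12+CP\eps$.
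Thus, for a class of $m$ chains,
\[
\log\nu(e^{PF'/\lambda})\le(P/\lambda)\big(\tfrac12+CP\eps\big)^{k+1}m.
\]
Since $RP\eps=o(1)$, H\"older's inequality gives
\[
\log\nu(e^{F/\lambda})\le(1+o(1))\eps^2\sum_{\mathcal S}2^{-k-1}.
\]

To bound the sum, count each chain from both of its ends.
There are at most $2^{1-d}|H|$ allowed sites $y$.
Each has $2(d-1)$ unit vectors $w$ perpendicular to its tube.
The chains leaving $y$ along $w$ contribute at most $\sum_{k\ge1}2^{-k-1}=\frac12$.
They contribute nothing if $y+2w$ is not allowed, in which case we call $(y,w)$ blocked.
Hence
\[
\sum_{\mathcal S}2^{-k-1}\le(d-1)2^{-d}|H|-\tfrac14\,\#\{\text{blocked pairs}\}.
\]
Let $T$ be an exposed $i$-tube with $T+2w\notin\cT$, and let $y,y+e_i$ be allowed sites of $T$.
If $y+2w$ and $y+e_i+2w$ were both allowed, their cubes would overlap and so lie in one tube, which could only be $T+2w$.
So at least one of the two pairs is blocked.
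Thus there are at least $L_1e(\cT)/4$ blocked pairs.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:pressure} and Proposition~\ref{prop:align}}

Put $b:=(6R+1)^d$.
By~\eqref{eq:vac}, any $k$ points with disjoint balls of radius $3R$ all lie in $\cV_m$ with probability at most $(bz)^{mk}$.
Hence $\E_ne^{|\cV_m\cap S'|}\le\exp\{2(bz)^m|S'|\}$ whenever $S'$ lies in one coset of $\Lambda_{B(0,3R)}$.
By H\"older's inequality,
\begin{equation}\label{eq:crowded}
\cV_m\text{ is }\big(1/b,\,2(bz)^m\big)\text{-thin}.
\end{equation}

Tile $\T_n$ by blocks of side $L_1$.
Let $\cG$ be the event that at most a fraction $\eps^3$ of the blocks are not clean, and that $|\cV_{2^d+1}|\le\eps^2z^{1/2}n^d$.
There are at most $(e\eps^{-3})^m$ ways to choose $m:=\lceil\eps^3(n/L_1)^d\rceil$ blocks, and each choice contains at least $m/2^d$ blocks with disjoint $\lambda$-neighborhoods.
By~\eqref{eq:typical}, the first condition fails with probability at most $e^{-m}$.
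By~\eqref{eq:crowded} and~\eqref{eq:tail}, the second fails with probability at most $\exp\{-\eps^2z^{1/2}n^d/(2b)\}$.
Therefore
\begin{equation}\label{eq:G}
\P_n(\cG^c)\le\tfrac12\exp\{-\lambda^{-2d-2}n^d\}.
\end{equation}

We now encode a packing $\sigma\in\cG$.
For a clean block $H$, let $\cT_H$ consist of those of its tubes that contain a cube inside $H$.
Keep a cube of $\sigma$ if it lies in a clean block $H$ and either lies in a tube, or belongs to a rod from Lemma~\ref{lem:rod} whose region is inside $H$.
Let $J$ be the set of the remaining sites of $\sigma$.
Each of them lies in a block that is not clean, or within distance $2R$ of the boundary of a block, or in $\cV_{2^d+1}$.
So $|J|\le2\eps^2z^{1/2}n^d$.
The sum of $\lambda^{|J|}$ over all sets $J$ obeying this bound is at most $\exp\{Cg\eps^2z^{1/2}n^d\}=\exp\{o(\eps^2)n^d\}$.

In each clean block, replace every kept rod by its chain.
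By Lemma~\ref{lem:rod}, this gives a packing $\xi_H$ of sites allowed for $\cT_H$.
We can recover $\sigma$ from $J$, the set of clean blocks and, for each clean block, the family $\cT_H$, the packing $\xi_H$ and the set of chains to be contracted.
Each contraction multiplies the weight $\lambda^{|\xi_H|}$ by $\lambda^{-1}$, so summing over the sets of chains gives a factor of at most $e^{F(\xi_H)/\lambda}$.
The clean blocks and their families can be chosen in at most $e^{Cn^d/L_1}=\exp\{o(\eps^2)n^d\}$ ways.
Lemma~\ref{lem:family} therefore gives, for $\alpha\ge0$,
\begin{equation}\label{eq:upper}
Z_n\,\P_n\Big(\cG,\ L_1\sum_{H\text{ clean}}e(\cT_H)\ge\alpha n^d\Big)\le\exp\Big\{\Big[2^{-d}\big(\eps+(d-1)\eps^2\big)-\frac{\alpha\eps^2}{16}+o(\eps^2)\Big]n^d\Big\}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:pressure}]
Take $\alpha=0$ in~\eqref{eq:upper} and use $\P_n(\cG)\ge\frac12$.
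The resulting upper bound on $Z_n$ matches Proposition~\ref{prop:lower}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:align}]
Fix a small constant $\alpha=\alpha(d)>0$.
By Proposition~\ref{prop:lower}, the probability in~\eqref{eq:upper} is at most $e^{-c\eps^2n^d}$.
So by~\eqref{eq:G}, outside an event of probability at most $\exp\{-\lambda^{-2d-2}n^d\}$, the event $\cG$ holds and $L_1\sum_He(\cT_H)<\alpha n^d$.
Assume this.

The set $E_i$ is $B$-local for $B=\{x\mid|x_i|\le2RM,\ |x_j|\le1\text{ for }j\ne i\}$.
Only a fraction $o(1)$ of $\Lambda_B$ lies in blocks that are not clean or within distance three of the boundary of a block.
Let $x\in E_i\cap\Lambda_B$ be any other point, lying in the block $H$.
By~\eqref{eq:tau}, $x$ is within distance one of an exposed $i$-tube of $\cT_H$.
Each such tube accounts for at most $CL_1/|B|$ points of $\Lambda_B\cap H$.
Hence
\[
|E_i\cap\Lambda_B|\le(C\alpha+o(1))|\Lambda_B|<\tfrac14|\Lambda_B|,
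\]
provided that $\alpha$ is small enough.
Now apply Lemma~\ref{lem:local}.
\end{proof}

\section{Columnar order}\label{sec:phases}

\subsection{Good boxes}

Put $L:=2\lceil\lambda^{2d+3}\rceil$ and $G:=\lceil g^2/\eps\rceil$.
Call $v\in\Z^d$ \textbf{good} if the following hold in $B(Lv,4L)$:
\begin{enumerate}[label=(\roman*)]
\item the sets $U,E_1,\dots,E_d,\cV_{2^d}$ are typical, with the parameters given by Propositions~\ref{prop:regular} and~\ref{prop:align} and by~\eqref{eq:crowded};
\item every axis-parallel segment of $G$ cells contains a vacancy.
\end{enumerate}
Otherwise call $v$ \textbf{bad}.
A set $A$ of bad points contains $c|A|$ points whose balls are disjoint and which fail the same one of these $d+3$ requirements.
By~\eqref{eq:typical}, Corollary~\ref{cor:first}(c) and a union bound, all points of $A$ are bad with $\P_n$-probability at most $q^{|A|}$, where $q:=e^{-cg^2}$.
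By Lemma~\ref{lem:transfer}(b), every periodic Gibbs measure $\P$ satisfies
\begin{equation}\label{eq:bad}
\P(\text{all }v\in A\text{ are bad})\le q^{|A|}\qquad\text{for all finite }A\subseteq\Z^d.
\end{equation}

\begin{lemma}\label{lem:label}
If $v$ is good, then $B(Lv,3L)$ is clean, and all tubes meeting it have the same direction $i$ and the same parity $u$.
We call $(i,u)$ the label of $v$.
Adjacent good points have the same label.
\end{lemma}

\begin{proof}
Cleanness is immediate.
Suppose that $E_i$ contains a point of $B(Lv,3L)$.
By~\eqref{eq:tau}, it then contains an $i$-segment of $L$ cells in this ball.
Typicality gives $L\le L/2+g^2\lambda^{2d+2}$, which is false.
So every $\tau_i$ is constant on $B(Lv,3L)$, and both claims follow from~\eqref{eq:tau}.
\end{proof}

For two packings $\sigma,\sigma'$, a \textbf{disagreement path} is a sequence of distinct sites of $\sigma\triangle\sigma'$ in which consecutive sites are at distance one.
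Consecutive cubes on such a path overlap, so they alternate between $\sigma$ and $\sigma'$.

\begin{lemma}\label{lem:confine}
Suppose that $v$ is good for both $\sigma$ and $\sigma'$, with the same label.
Then no disagreement path starting at a site $y\in B(Lv,L)$ reaches distance $L$ from $y$.
\end{lemma}

\begin{proof}
The two packings have the same tubes near $Lv$, say in direction $d$.
Put $P:=3g^2b$ and
\[
S:=y+[-3P,3P]^{d-1}\times[-3PG,3PG]\subseteq B(y,L-1).
\]
We have $(bz)^{2^d}|S|\le g^C\eps=o(1)$.
By Lemma~\ref{lem:rod} and the typicality of $\cV_{2^d}$, the two packings together have at most $P$ stray cubes at sites of $S$.

Consider a disagreement path that starts at $y$ and stays in $S$.
Its stray cubes divide the rest of it into at most $P+1$ stretches.
Each stretch stays in one tube and moves monotonically along it.
If a stretch has $m$ sites, then one of the packings covers $m$ consecutive cells of a line, so $m<G$ by (ii).
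Thus the path has at most $(P+1)G$ sites, and at most $2P$ of its steps change the first $d-1$ coordinates.
It cannot reach the boundary of $S$.
\end{proof}

\subsection{The $d2^{d-1}$ phases}

We use two standard results.
A $\boxtimes$-path is a path in $\Z^d$ with steps of sup norm one.

\begin{lemma}[Peierls argument]\label{lem:peierls}
Let $\mathcal B\subseteq\Z^d$ be a random set with $\P(A\subseteq\mathcal B)\le q^{|A|}$ for all finite $A$, where $q$ is small in terms of $d$.
Then almost surely $\Z^d\setminus\mathcal B$ has a unique infinite nearest-neighbor component $I$.
For each integer $s\ge0$, a given point is joined to distance $s$ by a $\boxtimes$-path avoiding $I$ with probability at most $(Cq)^{s+1}$.
\end{lemma}

\begin{proof}
The $\boxtimes$-components of $\mathcal B$ are almost surely finite.
Fill each one by adding the points that it separates from infinity.
The probability that a given point lies in the filling of a component of size $m$ is at most $(Cq)^m$.
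So almost surely every filling lies in a maximal one.
Distinct maximal fillings are not $\boxtimes$-adjacent, and the exterior $\boxtimes$-boundary of each is nearest-neighbor connected~\cite{timar}.
Hence the complement of their union is connected, and it is $I$.
A $\boxtimes$-path avoiding $I$ stays in one maximal filling, whose component has at least $s+1$ points if the path reaches distance $s$.
\end{proof}

\begin{theorem}[{Disagreement percolation~\cite{vdb}, in the form of~\cite[Theorem~8.2]{hp}}]\label{thm:dp}
Let $\sigma,\sigma'$ be independent samples from two Gibbs measures $\P,\P'$ of the same Markov random field.
If almost surely there is no infinite disagreement path, then $\P=\P'$ and this measure is extremal.
Moreover, for $f,f'$ as in Theorem~\ref{thm:main}(c), $|\Cov_\P(f,f')|$ is at most twice the probability that a disagreement path joins $A$ to $A'$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a), (c), (d) and (e)]
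In this proof, call a Gibbs measure ergodic if it is $L'\Z^d$-ergodic for some multiple $L'$ of $L$.
Let $\P$ be such a measure.
By~\eqref{eq:bad} and Lemmas~\ref{lem:label} and~\ref{lem:peierls}, the good points almost surely have a unique infinite component, and its points share one label.
Since $L'$ is even, this label is invariant under $L'\Z^d$.
So it is almost surely equal to a constant $\pi=(i,u)$, which we call the label of $\P$.
For every cell $x$, \eqref{eq:tau} gives
\[
\P\big(\tau_i(x)=u\text{ and }\tau_j(x)=*\text{ for all }j\ne i\big)\ge1-Cq>\tfrac12.
\]
This characterizes $\pi$ without reference to the grid $L\Z^d$.
Hence a symmetry of $\Z^d$ maps $\P$ to an ergodic Gibbs measure whose label $\pi'$ is such that $\cL_{\pi'}$ is the image of $\cL_\pi$.

Let $\P,\P'$ be ergodic with the same label $\pi$, and sample $\sigma,\sigma'$ independently.
The set of points that are bad for at least one sample satisfies the hypothesis of Lemma~\ref{lem:peierls}, with $2q$ in place of $q$.
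Let $I$ be the infinite component of its complement.
Every point of $I$ has label $\pi$ in both samples.
Suppose that a disagreement path joins $y$ to distance $D\ge2L$.
From each of its sites $y'$, it reaches distance $L$ in one of its two directions.
By Lemma~\ref{lem:confine}, $\lfloor y'/L\rfloor\notin I$.
So $\lfloor y/L\rfloor$ is joined to distance at least $D/L-1$ by a $\boxtimes$-path avoiding $I$.
This has probability at most $(Cq)^{D/L}\le e^{-D/L}$.
By Theorem~\ref{thm:dp}, $\P=\P'$, this measure is extremal, and (c) holds.

Every periodic Gibbs measure is a mixture of ergodic ones~\cite[Theorem~14.17]{georgii}.
A subsequential limit of the $\P_n$ is a periodic Gibbs measure, so some label occurs.
The symmetries act transitively on labels, so all labels occur.
Let $\P_\pi$ be the unique ergodic Gibbs measure with label $\pi$.
Then (e) follows from the ergodic decomposition, and (d) follows from uniqueness.
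The invariance in (a) is a special case of (d).
\end{proof}

\subsection{Microscopic characterization of columnar order}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Let $y\notin\cL_\pi$.
With $\P_\pi$-probability at least $1-Cq$, the point $\lfloor y/L\rfloor$ is good with label $\pi$.
On that event, $y\in\sigma$ implies that $Q_y$ is stray, and so $y\in\cV_{2^d}$ by Lemma~\ref{lem:rod}.
The bound~\eqref{eq:vac} holds for $\P_\pi$ by Lemma~\ref{lem:transfer}(b).
Therefore
\[
\P_\pi(y\in\sigma)\le Cq+(bz)^{2^d}\le g^C\lambda^{-1}.
\]

Let $\varrho$ be the mean number of cubes per site under $\P_\pi$.
Apply Lemma~\ref{lem:transfer}(a) to $f=\exp\{\delta|\sigma\cap[2,n-1]^d|\}$ and use Jensen's inequality.
This gives $\delta\varrho\le\Pi(\lambda e^\delta)-\Pi(\lambda)$ for all real $\delta$.
Taking $\delta=\pm\eps^{1/2}$ and using Theorem~\ref{thm:pressure}, we find that
\[
2^d\varrho=1-\eps/2+O(\eps^{3/2}).
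\]
The set $\cL_\pi$ has density $2^{1-d}$, and by (a) all its sites are occupied with the same probability.
The other sites contribute $O(g^C\eps^2)$ to $\varrho$.
So this probability is $\frac12-\frac\eps4+O(\eps^{3/2})$.
\end{proof}

\end{document}
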